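# The leading constant for clique subdivisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d(t)$ be the average degree needed to force a subdivision of $K_t$. We prove that $d(t)/t^2$ converges and that the limit is at most $1/5$. The previous upper bound was $10/23$, and the conjectured value is $9/64$. We also show that the average degree needed to force a *balanced* subdivision of $K_t$ is $(1/2+o(1))t^2$.

## 1. Introduction

Let $d(t)$ be the supremum of the average degrees of graphs with no subdivision of $K_t$. Mader [11] proved that $d(t)$ is finite. Bollobás and Thomason [3] and Komlós and Szemerédi [7] proved that $d(t)=\Theta(t^2)$, the latter with the upper bound $(1/2+o(1))t^2$. The main remaining question is the leading constant. The best bounds have been

$$\left(\tfrac{9}{64}+o(1)\right)t^2\le d(t)\le\left(\tfrac{10}{23}+o(1)\right)t^2 .$$

The lower bound is due to Łuczak (see [7]). The upper bound was proved in 2006 by Kühn and Osthus [8]. They also showed that *connectivity* $(1/4+o(1))t^2$ forces a subdivision of $K_t$, and that connectivity $(9/64+o(1))t^2$ does so in bipartite graphs. Montgomery's 2026 survey [12] records the displayed bounds and conjectures that the lower one is the truth.

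**Theorem 1.** *The limit $c^*=\lim_{t\to\infty}d(t)/t^2$ exists, and*
$$\tfrac9{64}\le c^*\le\tfrac15 .$$
*In triangle-free graphs, average degree $(1/6+o(1))t^2$ forces a subdivision of $K_t$.*

We do not prove that $c^*=9/64$. Theorem 1 closes about four fifths of the gap, and it improves the connectivity bound $1/4$ without assuming any connectivity. We also identify $c^*$ as the value of an extremal flow problem in which $t$ does not appear.

A subdivision is *balanced* if all its paths have the same length. Define $b(t)$ like $d(t)$, but for balanced subdivisions. Thomassen conjectured that $b(t)$ is finite, and Liu and Montgomery [9] proved this. After work of Wang [13], Gil Fernández, Hyde, Liu, Pikhurko and Wu [4] and Luan, Tang, Wang and Yang [10] showed that $b(t)=O(t^2)$. We determine the asymptotics.

**Theorem 2.** $b(t)=(1/2+o(1))t^2$.

**Method.** As in [7], we use sublinear expanders to reach a graph on $O(t^2)$ vertices and then apply regularity. In the reduced graph, we place the branch vertices in two adjacent clusters, as in [8], or in three.

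The main obstacle is that the neighbourhoods of these clusters may be separated by a small cut. Passing to a highly connected subgraph would lose too much average degree. Instead we prove an inequality (Lemma 6), valid in every graph, which says that few edges have small local connectivity. A second obstacle is that the neighbourhoods may overlap. We handle this by distributing the excess density of each edge over its triangles.

Logarithms are natural. We write $a\ll b$ to mean that $a$ is sufficiently small in terms of $b$.

## 2. The flow problem

A *network* $R$ is a finite simple graph with a mass $\mu(x)>0$ at each vertex and a density $p_{xy}\in[0,1]$ on each edge. Put $p_{xy}=0$ for non-edges. For a function $\phi$ on the edges, write

$$\Sigma(\phi)=\sum_{xy\in E(R)}\mu(x)\mu(y)\,\phi(xy).$$

The *average degree* of $R$ is $d(R)=2\Sigma(p)/\mu(V(R))$.

A *route* with ends $x,y$ is a walk $xz_1\dots z_ry$ with $r\ge1$. We allow $x=y$, and the *interior* vertices $z_i$ may equal $x$ or $y$. Given non-negative weights on routes, the *load* at $z$ is the total weight of the routes with $z$ in their interior, counted with multiplicity.

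A probability vector $\nu$ on $V(R)$ creates the following *demands*:

- $(1-p_{xy})\nu_x\nu_y$ for each unordered pair of distinct vertices $x,y$;
- $\nu_x^2/2$ for the pair $x,x$.

We call $\nu$ *routable* if routes can be weighted so that the routes joining each pair have total weight equal to its demand, and each $z$ has load at most $\mu(z)$. By shortening routes, we may assume that their interior vertices are distinct. Thus only finitely many routes matter.

A network is *blocked* if no probability vector is routable. From now on we **define**

$$c^*=\sup\{d(R):R\text{ is blocked}\}.$$

For example, take one edge $xy$ of density $3/4$, with both masses slightly less than $3/16$. If $\nu_x=\alpha\ge1/2$, the load at $y$ must be at least $\alpha^2/2+\alpha(1-\alpha)/4\ge3/16$. So this network is blocked, and $c^*\ge9/64$. This is Łuczak's example.

**Theorem 3.** *Every blocked network satisfies $d(R)\le1/5$. Every triangle-free blocked network satisfies $d(R)\le1/6$.*

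**Theorem 4.** $d(t)=(c^*+o(1))t^2$.

We prove Theorem 3 in Section 3. Sections 4 and 5 transfer it to graphs, and Section 6 completes the proofs.

## 3. Blocked networks are sparse

Write $D(x)=\mu(N(x))$. In a blocked network $D(x)<1/2$, since otherwise the vector concentrated at $x$ is routable. To an edge $xy$ we attach the following parameters:

- $p=p_{xy}$ and $q=1-p$;
- $f\le g$, the two numbers $D(x),D(y)$, and their harmonic mean $h=2fg/(f+g)$;
- $\gamma=\mu(N(x)\cap N(y))$ and $u=\mu(N(x)\cup N(y))=f+g-\gamma$;
- $\kappa$, the least mass of a vertex set meeting every path from $N(x)$ to $N(y)$.

In the definition of $\kappa$, one-vertex paths count, and the set may contain $x$ or $y$. We have $\kappa>0$ and $\gamma\le\kappa\le f\le h\le g$. If there are no isolated vertices, then

$$\Sigma(1/h)=\mu(V(R))/2. \tag{1}$$

### 3.1 Routing at edges and triangles

**Lemma 5.** *Let $xy$ be an edge, let $\lambda>0$, and let $m,\ell_x,\ell_y\ge0$ satisfy*
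$$m\le\lambda\kappa,\qquad m+\ell_x\le\lambda D(x),\qquad m+\ell_y\le\lambda D(y),\qquad m+\ell_x+\ell_y\le\lambda u .$$
*Then demands $m,\ell_x,\ell_y$ for the pairs $xy,xx,yy$ can be met with load at most $\lambda\mu(z)$ at every $z$.*

*Proof.* By scaling, assume $\lambda=1$. Send $\min(m,\gamma)$ along routes $xzy$ with $z\in\Gamma=N(x)\cap N(y)$. If $m>\gamma$, the max-flow min-cut theorem supplies the remaining $m-\gamma$ along paths from $N(x)$ to $N(y)$ in $R-\Gamma$. Shorten these paths so that each meets $N(x)$ once and $N(y)$ once.

The unused mass is now $D(x)-m$ in $N(x)$ and $D(y)-m$ in $N(y)$. In their union it is $u-m$ if $m\le\gamma$, and the sum of the preceding two amounts otherwise. By Hall's theorem we can place $\ell_x$ on routes $xzx$ and $\ell_y$ on routes $yzy$. ∎

For an edge with $\gamma>0$, put

$$C=\max\left\{\frac q\gamma,\ \frac{q+1/4}{f},\ \frac{q+1/2}{u}\right\}.$$

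Apply Lemma 5 to each edge of a triangle with $m=q/9$, $\ell_x=\ell_y=1/36$ and $\lambda=C/9$. Together these routings meet the demands of the uniform vector on the triangle. Hence every triangle $e_1,e_2,e_3$ of a blocked network satisfies

$$C(e_1)+C(e_2)+C(e_3)>9. \tag{2}$$

### 3.2 Few edges are badly connected

For each edge put
$$P=\frac2\kappa\left(\frac1\kappa-\frac1h\right).$$
The next proof uses a random ordering, in the spirit of the usual proof of the Caro–Wei bound.

**Lemma 6.** *In every network without isolated vertices,*
$$\Sigma(P)\le\sum_x\frac{\mu(x)}{D(x)}=\Sigma(f^{-2}+g^{-2}).$$

*Proof.* The equality is immediate. For the inequality, let points arrive at each vertex $x$ according to independent Poisson processes of rate $\mu(x)$. Join two points if their vertices are adjacent.

Call a point a *birth* if it has no earlier neighbour. The expected number of births is
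$$\sum_x\mu(x)\int_0^\infty e^{-D(x)s}\,ds=\sum_x\frac{\mu(x)}{D(x)} .$$

For each edge $xy$, fix a set $S_{xy}$ attaining $\kappa$. Let $\xi$ be a point at $x$ and $\eta$ a later point at $y$. Call $(\xi,\eta)$ a *bridge* if:

1. no point other than $\xi$ arrives in $S_{xy}$ before $\eta$; and
2. some point arrives in $N(y)\setminus S_{xy}$ before $\xi$.

Consider the graph of points just before $\eta$ arrives. If $(\xi,\eta)$ is a bridge, then the component of $\xi$ contains no other neighbour of $\eta$. Indeed, a path from $\xi$ to such a neighbour, with $\xi$ removed, would project to a walk from $N(x)$ to $N(y)$ avoiding $S_{xy}$. Also, by condition 2, the earliest neighbour of $\eta$ does not form a bridge with $\eta$.

So if $\eta$ is the later point of $j\ge1$ bridges, its arrival merges at least $j+1$ components. Only births increase the number of components. Therefore, at all times, there are at most as many bridges as births.

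Let $w=\mu(N(y)\setminus S_{xy})\ge D(y)-\kappa$. Conditions 1 and 2 concern disjoint vertex sets, so the expected number of bridges from $x$ to $y$ is $\mu(x)\mu(y)$ times
$$\int_0^\infty\!\!\int_0^s e^{-\kappa s}(1-e^{-wr})\,dr\,ds=\frac1{\kappa^2}-\frac1{\kappa(\kappa+w)}\ge\frac1{\kappa^2}-\frac1{\kappa D(y)} .$$
Sum over both orientations of every edge. ∎

### 3.3 Three types of edge

**Lemma 7.** *Every edge of a blocked network satisfies at least one of*
$$\text{(I)}\ \ p<\tfrac32-4h,\qquad \text{(II)}\ \ p<2-8h+4\gamma,\qquad \text{(III)}\ \ p\le\frac2{15h}+\frac P{720}.$$

*Proof.* Suppose $D(x)=g$, and consider $\nu_x=\alpha$, $\nu_y=\beta=1-\alpha$. By Lemma 5, for every $\alpha\in[0,1]$ one of the following four conditions fails:
$$q\alpha\beta\le\kappa,\qquad \tfrac12\alpha^2+q\alpha\beta\le g,\qquad \tfrac12\beta^2+q\alpha\beta\le f,\qquad \tfrac12-p\alpha\beta\le u .$$

Put $\Delta=g-f$ and take $\alpha=1/2+\Delta$. Then $\alpha\beta=1/4-\Delta^2$, and the second and third conditions are equivalent. Since $f+g<1$,
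$$2h=f+g-\frac{\Delta^2}{f+g}\le f+g-\Delta^2 .$$
If the second and third conditions fail, their sum gives $f+g<3/4-p/2+(2p-1)\Delta^2$, and (I) follows. If the fourth fails, then $f+g-\gamma<1/2-p/4+p\Delta^2$, and (II) follows.

Otherwise only the first condition fails. Decrease $\beta$, keeping $\alpha=1-\beta$, until $q\alpha\beta=\kappa$. Now the first and third conditions hold. Since $\kappa\ge\gamma$, the second and third together would imply the fourth. So the second fails, and
$$\kappa\le h\le g<s:=\tfrac12\alpha^2+\kappa .$$

The right side of (III) is affine in $1/h$. It therefore suffices to check (III) with $h$ replaced by $\kappa$ and by $s$. The first check is $p\kappa\le2/15$, which holds because $pq\alpha\beta\le1/16$. With $v=ps$, the second check is
$$v\le\frac2{15}+\frac1{720(q\beta)^2}.$$
Now
$$v^2q\beta=\alpha^2\beta\cdot p^2q\left(\tfrac\alpha2+q\beta\right)^2\le\tfrac4{27}\max\{\tfrac14p^2q,\ p^2q^3\}\le\tfrac4{729}.$$
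Hence $1/(720(q\beta)^2)\ge46v^4$. Finally, $v-46v^4\le\frac34\cdot184^{-1/3}<\frac2{15}$ for all $v\ge0$. ∎

### 3.4 The excess of an edge

Define the *allowance* $a$ and the *excess* $X$ of an edge by
$$a=\frac1{5h}+\frac{P-f^{-2}-g^{-2}}{720},\qquad X=p-a .$$

**Lemma 8.** *Suppose that $R$ is blocked and $D(x)\ge1/10$ for all $x$. Then every edge satisfies:*

(a) $X\le\gamma\left(\frac1{2g}-1\right)$;

(b) *if $\gamma>0$, then $X/\gamma\le3-C$ or $X/\gamma\le2-1/h$.*

*Proof.* Since $\kappa\le f$, we have $P\ge f^{-2}-(fg)^{-1}$. Thus
$$a\ge\frac1h\left(\frac15-\frac1{360g}\right)\ge\frac1h\left(\frac15-\frac1{360h}\right). \tag{3}$$
We claim that
$$a\ge\t\frac32-3h\qquad\text{and}\qquad a\ge2-\tfrac{11}2h. \tag{4}$$

For the first inequality, if $h\ge1/4$ then $ah>3/16\ge h(\frac32-3h)$. If $h\le1/4$, convexity gives $1/h\le14-40h$, so
$$ah-h(\tfrac32-3h)\ge3h^2-\tfrac{25}{18}h+\tfrac{29}{180}>0 .$$
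For the second, if $h\ge1/5$ then $ah>2/11\ge h(2-\frac{11}2h)$. If $h\le1/5$, then $1/h\le15-50h$, so
$$ah-h(2-\tfrac{11}2h)\ge\tfrac{11}2h^2-\tfrac{67}{36}h+\tfrac{19}{120}>0 .$$
Both quadratics have negative discriminant. This proves (4).

If (I) holds, then $X<-h$ by (4). If (III) holds, then
$$-X\ge\frac1{15h}-\frac{f^{-2}+g^{-2}}{720}>0, \tag{5}$$
because $f^{-2}+g^{-2}\le20/h$. So $X>0$ forces (II), and then $X<4\gamma-\frac52h$ by (4). As $\gamma\le f\le h$,
$$X>0\quad\Longrightarrow\quad X<\tfrac32\gamma\ \text{ and }\ \gamma>\tfrac58f. \tag{6}$$

*Proof of (a).* We may assume $X>0$, so (II) holds. Use $\gamma\le f$, $g\ge1/10$ and $f/(2g)=f/h-1/2$ to get
$$X-\gamma\left(\tfrac1{2g}-1\right)<2-8h-a+\gamma\left(5-\tfrac1{2g}\right)\le\tfrac52-8h-a+f\left(5-\tfrac1h\right).$$
For fixed $a$ and $h$, the last expression is affine in $f\in[h/2,h]$. It is non-positive at both endpoints by (4).

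*Proof of (b) when $3\gamma\ge1-a$.* Put $\Psi=X/\gamma$. Substituting $q=1-a-\gamma\Psi$ shows that $\Psi\le3-C$ is equivalent to the three inequalities
$$3\gamma\ge1-a,\qquad (f-\gamma)\Psi\le a+3f-\tfrac54,\qquad (u-\gamma)\Psi\le a+3u-\tfrac32 .$$
The first is our assumption. For the third, use (4), $h\le(u+\gamma)/2$ and (6):
$$a+3u-\tfrac32\ge3(u-h)\ge\tfrac32(u-\gamma)\ge(u-\gamma)\Psi .$$

For the second, (a) and (6) give $(f-\gamma)\Psi\le\frac38(\frac12-g)$. So it suffices to show that $a+3f+\frac38g\ge\frac{23}{16}=1.4375$. By (3), $a\ge\frac b{2f}+\frac b{2g}$, where $b=17/90$ if $g\ge1/4$ and $b=31/180$ otherwise. In the first case, AM–GM gives
$$a+3f+\tfrac38g\ge\sqrt{6b}+\tfrac12\sqrt{3b}>1.44 .$$
In the second case, $\frac b{2g}+\frac38g$ is decreasing for $g\le1/4$, so
$$a+3f+\tfrac38g\ge\sqrt{6b}+2b+\tfrac3{32}>1.45 .$$

*Proof of (b) when $3\gamma<1-a$.* By (4), $\gamma<h-1/6$. Hence $1/6<h<1/2$, and
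$$\gamma\left(\frac1h-2\right)\le T:=\frac43-2h-\frac1{6h}.$$
We show that $-X\ge T$. Since $\gamma<h-1/6$, (II) implies (I). Under (I) we have $-X>h\ge T$, because $3h+1/(6h)\ge\sqrt2$.

Suppose (III) holds, and write $H=1/h=3+y$, where $-1<y<3$. The numbers $1/f,1/g$ are at least $2$ and sum to $2H$, so $f^{-2}+g^{-2}\le(2H-2)^2+4$. By (5),
$$180H(-X-T)\ge3-5y+35y^2-y^3\ge3-5y+32y^2>0 .\qquad∎$$

### 3.5 Proof of Theorem 3

Suppose that $R$ is blocked and $d(R)>1/5$. Deleting a vertex with $D(x)<1/10$ preserves both properties. So we may assume that Lemma 8 applies.

We claim that every triangle $xyz$ satisfies
$$\frac{X_{xy}}{\gamma_{xy}}+\frac{X_{xz}}{\gamma_{xz}}+\frac{X_{yz}}{\gamma_{yz}}\le0. \tag{7}$$
If all three edges satisfy $X/\gamma\le3-C$, this follows from (2). Otherwise, by Lemma 8(b), some edge, say $xy$, has
$$\frac{X_{xy}}{\gamma_{xy}}\le2-\frac1{2D(x)}-\frac1{2D(y)} .$$
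By Lemma 8(a), the other two terms are at most $\frac1{2D(x)}-1$ and $\frac1{2D(y)}-1$. This proves (7).

Multiply (7) by $\mu(x)\mu(y)\mu(z)$ and sum over all triangles. Each edge $xy$ with $\gamma>0$ contributes exactly $\mu(x)\mu(y)X_{xy}$. Edges with $\gamma=0$ have $X\le0$ by Lemma 8(a). Hence $\Sigma(X)\le0$. By (1) and Lemma 6,
$$\Sigma(p)\le\Sigma(a)\le\mu(V(R))/10,$$
a contradiction.

Now suppose that $R$ is blocked and triangle-free, with $d(R)>1/6$. As before, assume $D(x)\ge1/12$ for all $x$. Replace $1/5$ by $1/6$ in the definition of $a$ and in (3). It suffices to show that $p\le a$ on every edge.

Since $\gamma=0$, averaging (II) with $p\le1$ gives (I). Under (I), $ph\le\min(h,9/64)$. Considering $h\le1/9$ and $h\ge1/9$ separately gives $ph+1/(360h)\le1/6$, so $p\le a$. Under (III), use $f^{-2}+g^{-2}\le24/h$ and $\frac2{15}+\frac{24}{720}=\frac16$. ∎

## 4. Graphs on $O(t^2)$ vertices

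Call a pair $(U,Y)$ of disjoint vertex sets *$(\varepsilon,\delta)$-smooth* if there is a function $w:Y\to[\delta,1]$ such that
$$\Big|e(T,S)-|T|\sum_{z\in S}w(z)\Big|\le\varepsilon|U||Y|\qquad\text{for all }T\subseteq U,\ S\subseteq Y.$$
This holds if $Y$ is a disjoint union of sets that each form an $\varepsilon$-regular pair of density at least $\delta$ with $U$. The following consequences are immediate.

- **(S1)** For nonempty $S\subseteq Y$, at most $\frac{2\varepsilon|Y|}{\delta|S|}|U|$ vertices of $U$ have fewer than $\delta|S|/2$ neighbours in $S$.
- **(S2)** At most $2\varepsilon|Y|/\delta$ vertices of $Y$ have fewer than $\delta|U|/2$ neighbours in $U$.
- **(S3)** If $U'\subseteq U$ and $|U'|\ge\lambda|U|$, then $(U',Y)$ is $(\varepsilon/\lambda,\delta)$-smooth.

**Lemma 9.** *Let $(U,Y)$ be $(\varepsilon,\delta)$-smooth, and let $B$ be a uniformly random $b$-subset of $U$. Then $(B,Y)$ is $(\zeta,\delta)$-smooth with probability at least $1-(4\varepsilon+1/b)/\zeta^2$.*

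*Proof.* For $v\in U$, let $\chi_v=\mathbf 1_{N(v)}-w\in[-1,1]^Y$. Splitting coefficients into positive and negative parts, smoothness gives $\sum_{v'\in U}|\langle\chi_v,\chi_{v'}\rangle|\le4\varepsilon|U||Y|$ for each $v$. So $Z=\sum_{v,v'\in B}|\langle\chi_v,\chi_{v'}\rangle|$ has expectation at most $(4\varepsilon b^2+b)|Y|$.

For all $T\subseteq B$ and $S\subseteq Y$, Cauchy–Schwarz gives $\langle\sum_{v\in T}\chi_v,\mathbf 1_S\rangle^2\le|Y|Z$. Apply Markov's inequality. ∎

The next proof uses dependent random choice with reciprocal codegrees, an idea of Alon, Krivelevich and Sudakov [2].

**Lemma 10.** *Fix $\eta,K>0$, and let $t$ be large. Suppose $G$ has at most $Kt^2$ vertices, at least $\eta t^2$ of which have degree at least $(1/2+\eta)t^2$. Then $G$ contains $K_t$ with every edge subdivided exactly once.*

*Proof.* Take $\varepsilon\ll\zeta\ll\delta\ll\eta,1/K$. Apply the degree form of Szemerédi's regularity lemma, and let $U$ be a cluster containing one of the high-degree vertices. Let $Y$ be the union of the clusters that form an $\varepsilon$-regular pair of density at least $\delta$ with $U$. Then $|Y|\ge(1+\eta)t^2/2$, and $(U,Y)$ is $(\varepsilon,\delta)$-smooth.

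All codegrees below are counted in $Y$. Call a pair in $U$ *poor* if its codegree is less than $\delta^2|Y|/4$. By (S1) applied twice, there are at most $6\varepsilon|U|^2/\delta^2$ poor pairs.

For $W\subseteq U$, let $\sigma(W)$ be the sum of the reciprocal codegrees of the poor pairs in $W$. Then $\sum_{z\in Y}\sigma(N(z)\cap U)$ is at most the number of poor pairs. By (S2), some $U'=N(z)\cap U$ satisfies
$$|U'|\ge\frac{\delta|U|}2,\qquad \sigma(U')\le\frac{12\varepsilon|U|^2}{\delta^2|Y|}.$$
A random $t$-subset $B\subseteq U'$ has $\mathbb E\,\sigma(B)\le96\varepsilon/\delta^4$. By (S3) and Lemma 9, we can fix $B$ so that $\sigma(B)\le1$ and $(B,Y)$ is $(\zeta,\delta)$-smooth.

We assign distinct common neighbours to the pairs in $B$ by Hall's theorem. Suppose that a family $\mathcal P$ of pairs violates Hall's condition, so the union $\Gamma\subseteq Y$ of their common neighbourhoods has $|\Gamma|<|\mathcal P|$. If all these pairs were poor, then $\sigma(B)\ge|\mathcal P|/|\Gamma|>1$. Hence $|\mathcal P|>|\Gamma|\ge\delta^2|Y|/4$.

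On the other hand, $S=Y\setminus\Gamma$ has at least $\eta t^2/2$ vertices, and no pair in $\mathcal P$ has a common neighbour in $S$. Applying (S1) twice gives $|\mathcal P|\le12\zeta Kt^2/(\delta^2\eta)$, a contradiction. ∎

**Lemma 11.** *Fix $\eta,K>0$, and let $t$ be large. Every graph $G$ with at most $Kt^2$ vertices and average degree at least $(c^*+\eta)t^2$ contains a subdivision of $K_t$. If $G$ is triangle-free, $c^*$ may be replaced by $1/6$.*

*Proof.* Take $\varepsilon\ll\delta\ll\eta,1/K$. For each $k$, take $\varepsilon'=\varepsilon'(k)\ll\zeta=\zeta(k)\ll\varepsilon,1/k$.

The strong regularity lemma [1, Lemma 4.1] gives an equitable partition into $k\ge1/\varepsilon$ clusters $V_x$, each split equitably into $l$ parts, with $kl$ bounded, such that:

- all but $\varepsilon k^2$ pairs of clusters are $\varepsilon$-regular;
- between any two clusters, all but $\varepsilon'l^2$ pairs of parts are $\varepsilon'$-regular;
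- for all but $\varepsilon k^2$ pairs of clusters, all but $\varepsilon l^2$ pairs of their parts have density within $\varepsilon$ of the density of the two clusters.

We ignore divisibility, and write $m$ for the size of a cluster. Note that $m\ge\eta t^2/k$.

*The network.* Choose a random part $U_x$ in each $V_x$. Make $xz$ an edge of $R$ if:

1. $(V_x,V_z)$ is $\varepsilon$-regular, with density $d_{xz}\ge2\delta$;
2. $(U_x,U_z)$ has density at least $d_{xz}-\varepsilon$;
3. all but $\sqrt\varepsilon\,l$ parts of $V_z$ form an $\varepsilon'$-regular pair of density at least $\delta$ with $U_x$, and likewise with $x,z$ exchanged.

By Markov's inequality, we can fix the parts so that only $O(\sqrt\varepsilon k^2)$ pairs of density at least $2\delta$ are non-edges. Give each edge density $p_{xz}=d_{xz}-\varepsilon<1$, and each vertex mass $(1-4\delta)m/t^2$. Then $d(R)\ge d(G)/t^2-O(\delta K)$. If $G$ is triangle-free, so is $R$. In either case of the lemma, $R$ is therefore not blocked. Fix a routable $\nu$, and a routing whose routes have distinct interior vertices.

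*Branch vertices.* For an edge $xz$, let $Y_{xz}\subseteq V_z$ be the union of the good parts in condition 3. Then $(U_x,Y_{xz})$ is $(\varepsilon',\delta)$-smooth. Discard from $U_x$ each vertex with fewer than $\delta m/4$ neighbours in $V_z$ for some $z\in N_R(x)$. By (S1), this discards at most a $2k\varepsilon'/\delta$ fraction of $U_x$.

Choose random sets $B_x$ from what remains, with sizes $\lfloor\nu_xt\rfloor$ or $\lceil\nu_xt\rceil$ summing to $t$. These are the branch vertices. A pair with one vertex in $B_x$ and the other in $B_y$ has *type* $xy$. With positive probability, both of the following hold.

- **(A)** The number of non-adjacent pairs of each type is at most $t^2$ times its demand, plus $\zeta t^2$.
- **(B)** For every edge $xz$ and every $S\subseteq V_z$ with $|S|\ge\delta^3m$, all but $\zeta t/3$ vertices of $B_x$ have at least $\delta|S|/4$ neighbours in $S$.

Property (A) follows from condition 2 and Azuma's inequality, since exchanging one branch vertex changes the count by at most $t$. Property (B) is trivial if $|B_x|\le\zeta t/3$. Otherwise it follows from Lemma 9, with smoothness parameter $(\varepsilon')^{1/4}$, and (S1) applied to $S\cap Y_{xz}$.

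Reserve each non-branch vertex with probability $\delta$. Fix an outcome in which each cluster has between $\delta m/2$ and $2\delta m$ reserved vertices, and each vertex of $B_x$ has at least $\delta^2m/8$ reserved neighbours in $V_z$ whenever $xz\in E(R)$.

We use the following observation. If $z_1\dots z_r$ is a walk in $R$ and $S_i\subseteq V_{z_i}$ are disjoint sets of size at least $2\varepsilon m$, then $G$ has a path $v_1\dots v_r$ with $v_i\in S_i$. Indeed, regularity shows inductively that at least $\varepsilon m$ vertices of each $S_i$ can be reached.

*Joining most pairs.* Process the routes in turn. For a route $xz_1\dots z_ry$ of weight $\omega$, join $\lfloor\omega t^2\rfloor$ new non-adjacent pairs of type $xy$ by paths that follow this route through unused, unreserved, non-branch vertices. Stop early if fewer than $\zeta t^2$ such pairs remain.

This is always possible. The load constraints leave at least $\delta m$ available vertices in every cluster. If $r\ge2$, then by (B) some remaining pair has at least $\delta^2m/4$ available neighbours in $V_{z_1}$ and $V_{z_r}$, respectively, and the observation applies. If $r=1$, two applications of (B) give a remaining pair with an available common neighbour in $V_{z_1}$.

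*Joining the rest.* By (A), at most $2\zeta k^2t^2$ non-adjacent pairs remain. The type of each has positive demand, and hence has a route. Replace any route $xzy$ by $xzxzy$. Now join these pairs one at a time through reserved vertices, using the observation. This needs at most $2\zeta k^2(k+2)t^2\le\delta^3m$ vertices in total, so enough reserved vertices and reserved neighbours always remain. ∎

## 5. Reduction to $O(t^2)$ vertices

Following [5] and [4], put $\sigma(x)=\varepsilon_1/\log^2(15x/k)$. A graph $H$ is an *$(\varepsilon_1,k)$-expander* if the following holds for every vertex set $X$ of size $x\in[k/2,|H|/2]$. After the deletion of any $d(H)\sigma(x)x$ or fewer edges, $X$ still has at least $\sigma(x)x$ neighbours outside $X$.

We use the following known result.

**Theorem 12** ([4, Theorems 2.6 and 2.8]). *There is $\varepsilon_1\in(0,1)$ such that, for all $0<\varepsilon_2<1/5$ and $M>0$, there are $K,d_0$ with the following property. Every bipartite $(\varepsilon_1,\varepsilon_2d)$-expander with minimum degree at least $d\ge d_0$ and $n\ge Kd$ vertices contains a balanced subdivision of a clique of order at least $M\sqrt d$.*

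Indeed, when $d\ge\log^{800}n$, Theorem 2.8 of [4] gives order $\sqrt d\,\lfloor\log^4(n/d)\rfloor$. Otherwise Theorem 2.6 of [4], due to Wang [13], gives order $\Omega(d)$.

For ordinary subdivisions, a version of the next lemma that loses a constant factor in the degree appears in [6]. We need to lose almost nothing, so we cannot begin by passing to a bipartite subgraph.

**Lemma 13.** *For all $0<\delta\le1/2$ and $M\ge1$ there are $K,d_0$ such that the following holds for $d\ge d_0$. Suppose $d(G)\ge d$, and $G$ has no balanced subdivision of a clique of order at least $M\sqrt d$. Then $G$ has a subgraph with at most $Kd$ vertices and average degree at least $(1-\delta)d$.*

*Proof.* **Step 1: $G$ is bipartite, or has maximum degree at most $Ld$.** Here $K$ and $d_0$ may depend on $L$. In the bipartite case take $L=1$.

We adapt the potential argument of [7]. Put $C=4L+2$ and $x_0=d/1000$, and define
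$$\ell(x)=\log\frac{120x}{\varepsilon_2d},\qquad \rho(x)=\frac C{\ell(x)^2},\qquad \psi(x)=\frac{28C}{\ell(\max\{x,x_0\})}.$$
Choose $\varepsilon_2$ so small that $\psi\le\delta$.

Let $H\subseteq G$ maximise $d(H)(1+\psi(|H|))$, and put $D=d(H)$. Then $D\ge(1-\delta)d$. Since $\psi$ is non-increasing, no subgraph of $H$ has average degree above $D$. Thus every $X\subseteq V(H)$ meets at least $D|X|/2$ edges. In particular, $H$ has minimum degree at least $D/2$.

*Claim.* If $x_0\le x=|X|\le|H|/2$ and $F$ is a set of at most $\rho(x)Dx$ edges, then $X$ has at least $\rho(x)x$ outside neighbours in $H-F$.

Suppose not, and let $Y$ consist of $X$ and these neighbours. Then $|Y|\le(1+\rho(x))x\le3x/2$ and $d(H[Y])\ge(1-3\rho(x))D$. The choice of $H$ gives $\psi(|Y|)-\psi(|H|)\le6\rho(x)$. But
$$\psi(|Y|)-\psi(|H|)\ge\psi(3x/2)-\psi(2x)=\frac{28C\log(4/3)}{\ell(3x/2)\,\ell(2x)}\ge7\rho(x).$$
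This proves the claim.

Let $H'$ be a spanning bipartite subgraph of $H$ with as many edges as possible. It contains at least half the edges of every cut of $H$, since otherwise switching the colours on one side of that cut would improve it. In particular, its minimum degree is at least $D/4\ge d/8$.

We check that $H'$ is an $(\varepsilon_1,\varepsilon_2d/8)$-expander. In the relevant range, $\sigma(x)\le\rho(x)/C$ and $\sigma(x)\le1/\log^2(7.5)<0.247$. Let $|X|=x$, and delete a set $F$ of at most $D\sigma(x)x$ edges.

- If $x<x_0$, each vertex of $X$ has at least $0.248D$ neighbours outside $X$ in $H'$. Some vertex keeps at least $D/1000\ge x/2$ of them.
- If $x\ge x_0$ and $G$ is bipartite, then $H'=H$ and the claim applies.
- If $x\ge x_0$ and $G$ has maximum degree at most $Ld\le2LD$, the claim shows that more than $\rho(x)Dx$ edges of $H$ leave $X$. So at least $(C/2-1)\sigma(x)Dx=2LD\sigma(x)x$ edges of $H'-F$ leave $X$. They reach at least $\sigma(x)x$ vertices.

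Theorem 12, applied with $d/8$ and $3M$, now gives $|H|\le Kd$.

**Step 2: the general case.** Pass to a minimal subgraph of average degree at least $d$. We may then assume that every subgraph of $G$ has average degree at most $2d$. Put
$$n=|G|,\qquad r=\lfloor\delta d/8\rfloor,\qquad \eta=\frac\delta{100M^2},\qquad L=\frac{32}{\eta\delta}.$$
Let $A$ be the set of vertices of degree above $Ld$, so $|A|\le2n/L$. Let $B$ be the set of vertices outside $A$ with at least $r$ neighbours in $A$.

Suppose that $|B|>|A|/\eta$. Keep exactly $r$ edges from each vertex of $B$ to $A$. The resulting bipartite graph has average degree at least $2r(1-\eta)$. By Step 1, it has a subgraph $H$ with $|H|=O(d)$ and $e(H)\ge(1-2\eta)r|H|$. Since $e(H)\le r|B\cap V(H)|$, we get $|A\cap V(H)|\le2\eta|H|$.

The vertices of $A$ with degree below $r/(8\eta)$ in $H$ therefore meet at most $r|H|/4$ edges of $H$. So at least $r/2$ vertices have degree at least $r/(8\eta)$ in $H$. With $t=\lceil M\sqrt d\rceil$, this degree is at least $t^2$. Lemma 10 gives a balanced subdivision of $K_t$, a contradiction.

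Hence $|B|\le|A|/\eta$, and the number of edges meeting $A$ is at most
$$d|A\cup B|+rn\le\delta dn/4 .$$
Delete these edges. The remaining graph has average degree at least $(1-\delta/2)d$ and maximum degree at most $Ld$. Apply Step 1 to it with parameters $\delta/2$, $2M$ and $2L$. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 4.** For the upper bound, fix $\eta>0$. Suppose that $t$ is large, $d(G)\ge(c^*+2\eta)t^2$, and $G$ has no subdivision of $K_t$. Lemma 13, with $M=3$, gives a subgraph on $O(t^2)$ vertices with average degree at least $(c^*+\eta)t^2$. This contradicts Lemma 11.

For the lower bound, fix a blocked network $R$. Replace each vertex $x$ by an independent set $V_x$ of size $\lfloor\mu(x)t^2\rfloor$. Insert each edge between $V_x$ and $V_y$ independently with probability $p_{xy}$. With high probability, the resulting graph $G_t$ has average degree $(d(R)+o(1))t^2$ and satisfies
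$$e(S,T)\le p_{xy}|S||T|+t^{7/4}$$
for all $x\ne y$ and all $S\subseteq V_x$, $T\subseteq V_y$ of size at most $t$. Indeed, each such inequality fails with probability at most $e^{-2t^{3/2}}$, and there are $e^{O(t\log t)}$ of them. Fix such a graph $G_t$ for every large $t$.

Suppose that infinitely many $G_t$ contain a subdivision of $K_t$. Let $\nu^t_x$ be the fraction of its branch vertices in $V_x$. Project each path joining non-adjacent branch vertices to a route, shorten the route so that its interior vertices are distinct, and give it weight $t^{-2}$. This respects all masses and supplies at least the demands of $\nu^t$, up to $o(1)$. A convergent subsequence yields a routable vector, a contradiction. Hence $d(t)\ge(d(R)-o(1))t^2$. ∎

**Proof of Theorem 1.** Combine Theorems 3 and 4 with the example in Section 2. For triangle-free graphs, repeat the upper bound argument using the last sentence of Lemma 11. ∎

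**Proof of Theorem 2.** Let $t\ge3$. In a balanced subdivision of $K_t$ inside a bipartite graph, the common path length is even. So all branch vertices lie on one side, and each of the $\binom t2$ paths uses a vertex on the other side. The graph $K_{s,s}$ with $s=\binom t2-1$ therefore shows that $b(t)\ge\binom t2-1$.

Conversely, fix $\eta>0$. Suppose that $t$ is large, $d(G)\ge(1/2+3\eta)t^2$, and $G$ has no balanced subdivision of $K_t$. Lemma 13 gives a subgraph on $O(t^2)$ vertices with average degree at least $(1/2+2\eta)t^2$. At least $\eta t^2$ of its vertices have degree at least $(1/2+\eta)t^2$. This contradicts Lemma 10. ∎

**What remains.** By Theorem 4, the conjecture $d(t)=(9/64+o(1))t^2$ is equivalent to the statement that every blocked network has average degree at most $9/64$. Our proof uses only vectors $\nu$ supported on at most three vertices, and such vectors cannot give a bound below $3/16$. To see this, take a large complete network with equal masses, all densities $3/4$, and total mass just below $1/4$. Every such $\nu$ has total demand at least $1/4$. A proof of the full conjecture must therefore use larger supports.
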